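\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Rp}{\mathcal{R}\mathrm{iem}^{+}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Homological invariance of the homotopy type of the space of positive scalar curvature metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed manifold of dimension $n\geq5$ with fundamental group $\pi$. We show that the homotopy type of its space of positive scalar curvature metrics is determined by its class in $ko_n(B\pi)$ if $X$ is spin, and by its class in ordinary homology if the universal cover is not spin. This settles the eight-dimensional case left open by Ebert and Wiemeler. We also prove that their general conjecture holds after taking the product with any closed manifold of dimension at least two.
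\end{abstract}
\maketitle

\section{Introduction}

We study the space $\Rp(X)$ of metrics of positive scalar curvature (psc-metrics) on a closed smooth $n$-manifold $X$, and ask how much of $X$ its homotopy type can detect. Refining the construction of Gromov and Lawson \cite{GL}, Chernysh \cite{Che} and Walsh \cite{Walsh} proved that this homotopy type is preserved by surgery on a sphere $S^p$ with $2\leq p\leq n-3$. For $n\geq5$, it therefore depends only on the bordism class of $X$ over its normal $2$-type; see \cite{EF}.

The first equivalence between manifolds which are not bordant, $\Rp(\HP^2)\simeq\Rp(S^8)$, is due to Korda\ss{} \cite{Kor}. Ebert and Wiemeler \cite{EW} conjecture that $\Rp(X)\simeq\Rp(Y)$ whenever $X$ and $Y$ admit psc-metrics and have the same dimension $n\geq5$ and the same normal $2$-type. They prove this for simply connected manifolds, except in the non-spin case with $n=8$. They also prove it for spin manifolds with certain fundamental groups, such as free and free abelian groups. Our result, proved in Section \ref{mainsec}, places no restriction on the fundamental group.
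\vspace{0.2cm}

\noindent{\bf Main Theorem.}
{\em Let $X$ and $Y$ be closed connected manifolds of dimension $n\geq5$, with fundamental groups identified with $\pi$.
\begin{enumerate}
\item[(a)] If $X$ and $Y$ are spin and have the same fundamental class in $ko_n(B\pi)$, then $\Rp(X)\simeq\Rp(Y)$.
\item[(b)] If $X$ and $Y$ have non-spin universal covers, the same orientation character $w$, and the same fundamental class in $H_n(B\pi;\Z^w)$, then $\Rp(X)\simeq\Rp(Y)$.
\item[(c)] If $X$ and $Y$ admit psc-metrics and have the same normal $2$-type, then $\Rp(X\times Z)\simeq\Rp(Y\times Z)$ for every closed connected manifold $Z$ with $\dim Z\geq2$.
\end{enumerate}}
\vspace{0.2cm}

\noindent By the theorem of Stolz and Jung (see \cite{RS,Fu}), the classes in (a) and (b) decide whether $\Rp(X)$ is empty. We show that they determine its whole homotopy type. Corollary \ref{conj} deduces new cases of the Ebert--Wiemeler conjecture. These include the missing simply connected case and, using a recent vanishing theorem \cite{MWXYZ}, all spin manifolds whose fundamental group has cohomological dimension at most $n+4$. The full conjecture is statement (c) with $Z$ a point, and we do not prove it.

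The idea of the proof is as follows. Call a psc-manifold $(M,g)$ invertible if adding it to another manifold, and restoring the normal $2$-type by surgery, induces an equivalence of spaces of psc-metrics. Such notions come from \cite{WalshH,ERW,FrH}, and the admissible splittings of \cite{EW} serve the same purpose. We do not attempt to split $M$. Instead, we observe that $M$ is invertible as soon as $M\sqcup-M$ can be removed by Gromov--Lawson surgeries and their inverses. In Section \ref{levels} we resolve into such steps the product of a surgery with a psc-manifold, even when that surgery has codimension two. It follows that every bundle with psc fibres over a base of dimension at least two is invertible. The same holds for the boundaries which arise in Baas--Sullivan theory. The bordism computations behind the Stolz--Jung theorem then complete the proof.

\section{Background}

Throughout, $n\geq5$. A psc-metric on a compact manifold with boundary is assumed to be a product near the boundary. An {\em isotopy} is a path of psc-metrics. For closed $M$, the space $\Rp(M)$ has the homotopy type of a CW-complex \cite{Palais}, so weak equivalences between such spaces are homotopy equivalences.

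A {\em torpedo metric} $g^k_{tor}(\delta)$ on $D^k$ is a smooth metric $dr^2+u(r)^2ds_{k-1}^2$ with $\scal\geq(k-1)(k-2)/\delta^2$, where $u$ is concave and equals $\delta$ near the boundary. The two {\em standard pieces}
\begin{equation}\label{std}
\bigl(S^{j-1}\times D^k,\ \epsilon^2ds_{j-1}^2+g^k_{tor}(\delta)\bigr),\qquad
\bigl(D^j\times S^{k-1},\ g^j_{tor}(\epsilon)+\delta^2ds_{k-1}^2\bigr)
\end{equation}
have the same boundary. Their scalar curvature is non-negative, and it is positive if $k\geq3$. We use the results of Chernysh and Walsh in the following form.

\begin{Theorem}[{\cite[Theorems 1.1, 1.2 and 1.6]{EF}}]\label{CW}
Let $M$ be a compact manifold.
\begin{enumerate}
\item Restriction $\Rp(M)\to\Rp(\partial M)$ is a Serre fibration.
\item Let $N\times D^k$ be embedded in the interior of $M$ in codimension zero, where $k\geq3$ and $N$ is a round sphere or a point. The inclusion into $\Rp(M)$ of the metrics which restrict to $g_N+g^k_{tor}(\delta)$ is a weak equivalence. This remains true with a fixed boundary metric.
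\end{enumerate}
\end{Theorem}

Let $M_\phi$ be the result of surgery on $\phi:S^p\times D^{n-p}\hookrightarrow M$, where $M$ is closed and $p\leq n-3$. By (2), exchanging the pieces (\ref{std}) defines a homotopy class of maps
$$\sigma_\phi:\Rp(M)\longrightarrow\Rp(M_\phi),$$
the {\em surgery map}. It is a homotopy equivalence if $p\geq2$. We allow $p=-1$, in which case $\sigma_\phi$ adds a disjoint round sphere. Different choices of torpedo metrics are joined by interpolating their warping functions, so by (1) they give the same $\sigma_\phi$. Isotopic embeddings give the same map, up to the induced diffeomorphism. The surgery maps of disjoint embeddings commute, since by (2) metrics can be made standard on both at once.

Let $B\to BO$ be a fibration with $B$ connected. A {\em $B$-manifold} is a manifold with a lift of its stable normal bundle to $B$, and $\Omega_n^B$ is the associated bordism group. We call a closed $B$-manifold of dimension $n$ {\em full} if the lift is $2$-connected. Two manifolds have the same normal $2$-type if both are full for some $B$. We always assume that a full manifold exists.

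A surgery on $S^p$ is {\em admissible} if $-1\leq p\leq n-3$ and the $B$-structure has been extended over its trace. It is {\em low} if, in addition, $p\leq1$. By surgery below the middle dimension, every closed $B$-manifold of dimension $n$ can be made full by low surgeries.

\begin{Theorem}[{\cite[Theorem 1.5]{EF}; see also \cite[Section 2]{EW}}]\label{bord}
If $K$ and $L$ are full and $[K]=[L]\in\Omega^B_n$, then $\Rp(K)\simeq\Rp(L)$.
\end{Theorem}

\begin{Definition}
A class $x\in\Omega_n^B$ is {\em neutral} if $\Rp(K)\simeq\Rp(L)$ for all full $K$ and $L$ with $[L]-[K]=x$.
\end{Definition}

\noindent Since every class has a full representative, the neutral classes form a subgroup.

We need two further constructions. If $b_s$, $s\in I=[0,1]$, is a smooth isotopy on a closed manifold, then $dt^2+b_{\lambda(t)}$ is a psc-metric whenever $|\lambda'|$ and $|\lambda''|$ are small enough \cite{Gajer}. We call it a {\em slow cylinder}.

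A {\em psc-bundle} is a smooth bundle $E\to N$ over a compact manifold, with closed fibres and a smooth family of psc-metrics on the fibres. Choose a metric on $N$ and a horizontal distribution, and scale lengths in the fibres by $t$. By O'Neill's formulae \cite[Chapter 9]{Besse}, the resulting scalar curvature is $t^{-2}\scal_{fibre}+O(1)$. It is thus positive for all small $t$, uniformly over compact families of choices. These {\em collapsed metrics} form a single isotopy class.

\section{Some observations about surgery maps}

For a sequence $\alpha$ of admissible surgeries, we write $\sigma_\alpha$ for the composite of the surgery maps. For $n\geq6$, Frenck has shown that such composites into a full manifold depend only on the bordism class of the trace \cite{FrM}. We need less than this, and give a direct argument which includes $n=5$.

\begin{Lemma}\label{commute}
Let $\alpha$ and $\beta$ be sequences of admissible surgeries starting from the same manifold, with $\beta$ low. There are sequences $\alpha'$ following $\beta$, and $\beta'$ following $\alpha$, which end at the same $B$-manifold and satisfy $\sigma_{\alpha'}\sigma_\beta\simeq\sigma_{\beta'}\sigma_\alpha$. Their surgery spheres have the same dimensions as those of $\alpha$ and $\beta$ respectively.
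\end{Lemma}

\begin{proof}
For single surgeries, the two spheres can be made disjoint because $(n-3)+1<n$. In general, fill in a rectangular grid with such squares.
\end{proof}

\begin{Lemma}\label{cancel}
Let $\phi$ be an admissible $p$-surgery on a full manifold $K$.
\begin{enumerate}
\item If $p\geq1$, then $K_\phi$ is full and $\sigma_\phi$ is a homotopy equivalence.
\item If $p\leq0$, there is an admissible $(p+1)$-surgery $\psi$ on $K_\phi$, with full result, such that $\sigma_\psi\sigma_\phi$ is a homotopy equivalence.
\end{enumerate}
\end{Lemma}

\begin{proof}
Connected sum with a round sphere induces an equivalence $\Rp(K)\to\Rp(K\#S^n)$. Indeed, the round metric is isotopic to a double torpedo, and with that choice the map removes a torpedo and puts it back. This proves (2) for $p=-1$.

We next recall a cancellation argument from \cite{Walsh1}. For $0\leq p\leq2$ and $q=n-p-1$, let $m_p$ be the union of the standard pieces on $S^n=S^p\times D^{q+1}\cup D^{p+1}\times S^q$. It has the form $dt^2+a(t)^2ds_p^2+b(t)^2ds_q^2$, where $a$ and $b$ are concave and $a'\leq0\leq b'$. Interpolate $(a,b)$ linearly with the functions of a round metric. All sectional curvatures stay non-negative and those tangent to $S^q$ stay positive, so $m_p$ is isotopic to a round metric.

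For $p\leq1$, the standard $p$-surgery turns $m_p$ into the product of a double torpedo on $S^{p+1}$ and a round $S^q$. This is isotopic to the product of a round $S^{p+1}$ and a double torpedo on $S^q$, which the standard $(p+1)$-surgery turns into $m_{p+1}$. Both surgeries commute with connected sum. Hence this standard cancelling pair, performed in a disk of $K$, induces an equivalence.

Suppose that $p=0$. As $\pi_1K\to\pi_1B$ is onto, the feet of $\phi$ can be joined by an arc so that the resulting loop in $K_\phi$ is null-homotopic in $B$. One of the two framings of this loop then defines an admissible surgery $\psi$. A neighbourhood of the feet and the arc is a disk in which $\phi$ is standard. Changing the parametrisation of this disk by a full twist about the arc interchanges the two framings, so we may take $\psi$ to be standard too. The combined trace is a cylinder, so the result is full. This proves (2).

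Suppose that $p\geq1$. The trace maps $2$-connectedly to $B$, and it is obtained from $K_\phi$ by attaching a cell of dimension $n-p\geq3$. Thus $K_\phi$ is full. It remains to show that $\sigma_\phi$ is an equivalence when $p=1$. As $\pi_2(B,K)=0$, the surgery circle bounds an embedded disk in $K$ whose union with the core of the handle is null-homotopic in $B$. So $w_2$ vanishes on this sphere, and the framing of $\phi$ is the one determined by the disk. Hence $\phi$ is the first surgery of a standard cancelling pair. The second is a $2$-surgery, which induces an equivalence, and therefore so does $\phi$.
\end{proof}

\begin{Lemma}\label{full}
If $\alpha$ is a sequence of admissible surgeries from a full manifold $K$ to a full manifold $K'$, then $\sigma_\alpha$ is a homotopy equivalence.
\end{Lemma}

\begin{proof}
We use induction, first on the number of $(-1)$-surgeries and then on the length of $\alpha$. Write $\alpha$ as a $p$-surgery $\phi$ followed by a sequence $\gamma$. If $p\geq1$, apply Lemma \ref{cancel}(1) to $\phi$ and the inductive hypothesis to $\gamma$. Otherwise, choose $\psi$ as in Lemma \ref{cancel}(2). Lemma \ref{commute} gives
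$$\sigma_{\psi'}\sigma_\alpha\simeq\sigma_{\gamma'}(\sigma_\psi\sigma_\phi),$$
where $\psi'$ is a $(p+1)$-surgery on $K'$ and $\gamma'$ starts from a full manifold.

If $p=0$, then $\psi'$ has full result and $\sigma_{\psi'}$ is an equivalence. By induction $\sigma_{\gamma'}$ is an equivalence, and hence so is $\sigma_\alpha$. If $p=-1$, follow $\psi'$ by a $1$-surgery $\chi$ as in Lemma \ref{cancel}(2). Then $\sigma_\chi\sigma_{\psi'}$ is an equivalence. So is $\sigma_\chi\sigma_{\gamma'}$, which involves fewer $(-1)$-surgeries, and the claim follows.
\end{proof}

\begin{Definition}
A closed $B$-manifold $M^n$ with a psc-metric $g$ is {\em invertible} if, for every full $K$ and every sequence $\alpha$ of admissible surgeries from $K\sqcup M$ to a full manifold $K'$, the map
$$\Phi_\alpha:\Rp(K)\to\Rp(K'),\qquad h\mapsto\sigma_\alpha(h\sqcup g),$$
is a homotopy equivalence.
\end{Definition}

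\begin{Definition}
Let $W$ be a cobordism between closed psc-manifolds $(M_0,g_0)$ and $(M_1,g_1)$. We say that $W$ {\em links} $g_0$ to $g_1$ if it can be cut into finitely many cobordisms, with psc-metrics on the cuts, each of one of the following kinds.
\begin{enumerate}
\item A cylinder whose two end metrics are isotopic.
\item The trace of a surgery of codimension at least three on {\em either} of its ends, whose surgery map carries the isotopy class on that end to the isotopy class on the other.
\end{enumerate}
\end{Definition}

There is also a relative notion. Suppose that $(T_0,h_0)$ and $(T_1,h_1)$ have the same Riemannian boundary, and that $W$ is a cobordism between them relative to the boundary. We say that $W$ links $h_0$ to $h_1$ if $W\cup(C\times I)$ links $h_0\cup c$ to $h_1\cup c$ for every compact psc-manifold $(C,c)$ with this boundary. Deforming $c$ by Theorem \ref{CW}(1) shows the following.
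\begin{equation}\label{neck}
\parbox{0.85\textwidth}{\em Linking is preserved by isotopies of $h_0$ and $h_1$ whose boundary values agree with each other at all times.}
\end{equation}

\begin{Lemma}\label{inv}
Invertibility has the following properties.
\begin{enumerate}
\item The empty manifold is invertible.
\item If a $B$-cobordism links $g_0$ to $g_1$, and one of them is invertible, then so is the other.
\item If $(M\sqcup M',g\sqcup g')$ is invertible, then so is $(M,g)$.
\item If $(M,g)$ is invertible, then $[M]$ is neutral.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) is Lemma \ref{full}, and (4) follows from Theorem \ref{bord}.

For (2), we first show that, for fixed $K$, the condition on $\Phi_\alpha$ does not depend on $\alpha$. Fix a low sequence $\beta$ from $K\sqcup M$ to a full manifold. Apply Lemma \ref{commute} to $\alpha$ and $\beta$, and make the common result full by further surgeries. By Lemma \ref{full}, the maps $\Phi_\alpha$ and $\Phi_\beta$ become homotopic after composition with equivalences.

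Now suppose that $g_1$ is obtained from $g_0$ by one admissible surgery. Every map $\Phi$ for $g_1$ is then also a map $\Phi$ for $g_0$. So $g_0$ is invertible exactly when $g_1$ is. Isotopies change $\Phi$ by a homotopy, and (2) follows.

For (3), start with $K$ and add $M$, then $M'$, then $M$ again, making the result full each time. This gives three composable maps $\Phi_1,\Phi_2,\Phi_3$. By hypothesis, $\Phi_2\Phi_1$ and $\Phi_3\Phi_2$ are equivalences. Thus $\Phi_2$ has both a left and a right homotopy inverse. It is an equivalence, and hence so is $\Phi_1$.
\end{proof}

\section{Some observations about level sets}\label{levels}

We now give a criterion for linking which is stable under perturbation. Let $f$ be a function on a Riemannian manifold $(W,G)$. For a unit vector $\nu$ such that $df$ vanishes on $\nu^\perp$, put $A=\Hess f|_{\nu^\perp}$ and
$$\Theta(\nu)=|df|^2\bigl(\scal_G-2\Ric_G(\nu,\nu)\bigr)+(\tr A)^2-|A|^2 .$$
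At a regular point, the Gauss equation says that $\Theta$ is $|df|^2$ times the scalar curvature of the level set. At a critical point, every unit vector $\nu$ is allowed.

\begin{Definition}
Let $W^{n+1}$ be a compact cobordism, and let $f:W\to[a,b]$ have its two ends as regular level sets $f^{-1}(a)$ and $f^{-1}(b)$. The pair $(G,f)$ is a {\em sweep} if $\Theta(\nu)>0$ for all allowed $\nu$.
\end{Definition}

This condition is open in the $C^2$-topology, because the unit sphere bundle is compact and a limit of allowed vectors is allowed.

Let $\cC$ be the set of symmetric forms on $\R^{n+1}$ whose restriction $A$ to every hyperplane satisfies $\tr A>|A|$. It is an open convex cone, and it contains the orthogonal projections of rank at least three. The inequality $\tr A>|A|$ forces $A$ to have two positive eigenvalues. Applying this to the hyperplane orthogonal to a top eigenvector, we see that each form in $\cC$ has at least three. At a critical point of a sweep, $\tr A$ never vanishes, so either $\Hess f$ or $-\Hess f$ lies in $\cC$.

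Our examples are thin hypersurfaces. For a compact Riemannian manifold $(Q,h)$ and a function $\psi$ on $Q$, let
$$\Sigma_\delta(\psi)=\{(q,y)\in Q\times\R^k:\ |y|^2=\delta^2\psi(q)\}.$$
Case (1) of the next lemma is a variant of Carr's construction \cite{Carr}. Case (2) is related to the circle-invariant metrics of \cite{BB,Wi}. We write $\Delta=\tr\Hess$.

\begin{Lemma}\label{thin}
Assume one of the following.
\begin{enumerate}
\item $k\geq3$.
\item $k=2$, $\scal_h>0$, $\Delta\psi\leq0$ wherever $\psi\geq0$, and $\Delta\psi<0$ wherever $\psi$ and $d\psi$ both vanish.
\end{enumerate}
Then, for all small $\delta$, the function $f=|y|^2/\delta^2-\psi$ has $\Theta>0$ along $\Sigma_\delta(\psi)$. The bound on $\delta$ is uniform over compact families of such pairs $(h,\psi)$.
\end{Lemma}

\begin{proof}
Put $\lambda=2/\delta^2$ and let $P$ be the projection to $\R^k$. Then $\Hess f=\lambda P-\Hess\psi$, and $|df|^2=2\lambda\psi+|d\psi|^2$ on $\Sigma_\delta(\psi)$. In case (1) we have $P\in\cC$, so $\Theta\geq c\lambda^2-O(\lambda)$ with $c>0$.

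In case (2), let $s$ be the squared length of the $Q$-component of $\nu$. The form $P|_{\nu^\perp}$ has eigenvalues $1,s,0,\dots,0$. The first eigenvector can be taken in $\R^2$, where $\Hess\psi$ vanishes. Moreover, the trace of $\Hess\psi$ on $\nu^\perp$ is $\Delta\psi+O(s)$. Hence
$$(\tr A)^2-|A|^2=2\lambda^2s-2\lambda\Delta\psi+O(\lambda s+1).$$
Since $|df|^2\Ric(\nu,\nu)=\Ric_h(\nabla\psi,\nabla\psi)$ is bounded, we obtain
$$\frac{\Theta}{2\lambda}=\psi\scal_h-\Delta\psi+\lambda s+O(s+\lambda^{-1}).$$
The identity $s(2\lambda\psi+|d\psi|^2)=|d\psi|^2$ gives $\lambda s\geq2c|d\psi|^2$, for some $c>0$ and all $\lambda\geq1$. So, for large $\lambda$,
$$\frac{\Theta}{2\lambda}\geq\psi\scal_h-\Delta\psi+c|d\psi|^2-O(\lambda^{-1}).$$
On the compact set $\{\psi\geq0\}$, the three terms $\psi\scal_h$, $-\Delta\psi$ and $c|d\psi|^2$ are non-negative and have no common zero. This proves the lemma.
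\end{proof}

Fix a smooth concave function $\tau$ with $\tau(1)=0$ and $\tau=1$ on $[2,\infty)$. For small $\delta$, the hypersurface $|y|^2=\delta^2\tau(r)$ in $[1,3]\times\R^k$ is a torpedo of radius $\delta$. Indeed, it is convex, and $k-1$ of its principal curvatures equal $\delta^{-1}(\tau+\delta^2\tau'^2/4)^{-1/2}$. This is at least $\delta^{-1}$, because the expression in brackets increases to $1$.

Consequently, let $D^j=\{r\leq3\}$ carry a torpedo metric which is cylindrical for $r\geq\frac12$. Then the two pieces (\ref{std}) are $\Sigma_\delta(\tau(r))$ and $\Sigma_\delta(1)$.

\begin{Lemma}\label{sweep}
If $(G,f)$ is a sweep on $W$, then $W$ links the metrics induced on its two ends.
\end{Lemma}

\begin{proof}
By openness, we may assume that $f$ is a Morse function with distinct critical values. Over an interval of regular values, the level sets form an isotopy. It thus suffices to treat a single critical point $z$, with $f(z)=0$. Replacing $f$ by $-f$ if necessary, we have $H=\Hess_zf\in\cC$. Choose normal coordinates $v=(x,y)\in\R^j\times\R^k$ along the negative and positive eigenspaces of $H$, so that $k\geq3$.

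\medskip
\noindent{\bf Stage 1.} We make the sweep standard near $z$, by a logarithmic cut-off of the kind used in \cite{BH}. Let $f_1=|y|^2/\delta^2-|x|^2$. Here $\delta$ is a small constant depending only on $j$ and $k$. It is chosen so that $H_1=\Hess f_1\in\cC$, and so that Stage 2 applies. The forms $H_s=(1-s)H+sH_1$, $s\in I$, are non-degenerate and make up a compact subset of $\cC$.

Inside the ball $|v|<\rho$, use a cut-off at scale $\rho$ to make $G$ Euclidean near $z$. As $G$ differs from the Euclidean metric by $O(|v|^2)$, the curvature stays bounded independently of $\rho$, and the Christoffel symbols are $O(\rho)$. Given $\eta>0$, choose a function $\chi$ with values in $I$, supported in this ball and equal to $1$ near $z$, such that $|v||\partial\chi|+|v|^2|\partial^2\chi|\leq\eta$. Then $f'=(1-\chi)f+\chi f_1$ satisfies
$$\Hess f'=H_{\chi(v)}+O(\rho+\eta),\qquad df'=H_{\chi(v)}v+O\bigl((\rho+\eta)|v|\bigr)$$
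on the ball. For small $\rho$ and $\eta$, we therefore obtain a sweep with the same ends and no new critical points.

After rescaling $G$ and $f$, we may now assume that $G$ is Euclidean and $f=f_1$ on $\{|x|,|y|\leq6\}$. We may also assume that $[-1,1]\subset[a,b]$ contains no other critical value.

\medskip
\noindent{\bf Stage 2.} If $j=0$, passing the critical point adds a round sphere. Suppose that $j\geq1$, and put $r=|x|$. Over $\{r\leq6\}$, the level $t\in[-1,1]$ is $\Sigma_\delta(\psi_t)$, where $\psi_t=r^2+t$.

Choose a metric $h$ on $\{r\leq6\}$ which is Euclidean for $r\geq5$, and which on $\{r\leq4\}$ is a torpedo, cylindrical for $r\geq\frac12$. On $\{2\leq r\leq6\}$, choose a smooth family of positive functions $\psi'_t$, equal to $1$ for $r\leq4$ and to $\psi_t$ for $r\geq5$. Extend $\psi'_1$ inwards by $1$, and $\psi'_{-1}$ by $\tau(r)$.

Deform the Euclidean metric linearly to $h$, and $\psi_t$ linearly to $\psi_t'$. We do this over $\{2\leq r\leq6\}$ for all $t$, and over the whole of the level set in the chart for $t=\pm1$. Zero remains a regular value. These data form a compact family which does not depend on $\delta$, so Lemma \ref{thin}(1) gives positive scalar curvature throughout, once $\delta$ is small.

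After the deformation, the parts of the levels $-1$ and $1$ over $\{r\leq3\}$ are the two pieces (\ref{std}). As $t$ runs from $-1$ to $1$, their complements are joined by an isotopy which is constant near the boundary. Hence the surgery map of the handle at $z$ carries the isotopy class of the lower level to that of the upper level.
\end{proof}

The next lemma is the key geometric step. Note that it allows codimension $k=2$.

\begin{Lemma}\label{product}
Let $F$ be a closed psc-manifold, let $j\geq0$ and $k\geq2$, and suppose that $\dim F+j+k=n+1$. Then $F\times D^j\times D^k$ links the products of $F$ with the two pieces (\ref{std}). If $k\geq3$, then $F$ may instead be flat, and the factors $D^k$ and $S^{k-1}$ may be twisted by a flat $O(k)$-bundle over $F$.
\end{Lemma}

\begin{proof}
We may assume that $F$ is connected. By (\ref{neck}), we may choose the torpedo metrics, and may take $\delta$ as small as we like. Let $Q=F\times D^j$, with $D^j=\{r\leq3\}$ as above. We must link $\Sigma_\delta(1)$ to $\Sigma_\delta(\tau(r))$. If $j=0$, we put $r=0$, and the second manifold is empty.

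Every function used below is a positive constant on $\{2\leq r\leq3\}$. Over this set, each hypersurface is therefore a product with a round $S^{k-1}$, whose radius lies in a compact interval. Given a complement $(C,c)$, Theorem \ref{CW}(1) extends $c$ to a family of psc-metrics parametrised by this interval, which we may take to be smooth. We use this one family to close up all the isotopies and sweeps below. The radius is $\delta$ at the beginning and at the end, so the metric on $C$ returns to $c$.

Suppose that $k\geq3$. Choose $\Psi>0$ on $Q$, with $\Psi<1$ for $r<1$ and $\Psi=1+\tau(r)$ for $r\geq1$. By Lemma \ref{thin}(1), linear interpolation gives an isotopy from $\Sigma_\delta(1)$ to $\Sigma_\delta(\Psi)$. By the same lemma, the levels
\begin{equation}\label{lev}
\{\Psi-|y|^2/\delta^2=t\}=\Sigma_\delta(\Psi-t),\qquad0\leq t\leq1,
\end{equation}
form a sweep, which ends at $\Sigma_\delta(\tau(r))$. Now apply Lemma \ref{sweep}. The estimates are local in $F$ and do not use its curvature, so the last assertion of the lemma follows too.

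Suppose that $k=2$. Then $Q$ is a psc-manifold of dimension $n-1$. By Theorem \ref{CW}(2), after an isotopy supported in $\{r<\frac12\}$, it contains a torpedo $D^{n-1}$. Perform the standard $1$-surgery on $D^{n-1}\times S^1\subset\Sigma_\delta(1)$. To describe the result, let $Q'$ be obtained from $Q$ by replacing the torpedo with a cylinder $S^{n-2}\times[1,3]$, whose free end is $S_0=S^{n-2}\times\{1\}$. The result is $\Sigma_\delta(\psi_0)\subset Q'\times\R^2$, where $\psi_0$ equals $\tau$ on this cylinder and $1$ elsewhere. Note that $\Delta\psi_0\leq0$.

On $Q'\cap\{r\leq1\}$, solve the Dirichlet problem
$$\Delta\Psi=-\eta,\qquad\Psi|_{S_0}=0,\qquad\Psi|_{\{r=1\}}=1.$$
For small $\eta>0$, the maximum principle and Hopf's lemma show that $0<\Psi<1$ in the interior and that $d\Psi\neq0$ on the boundary. Extend $\Psi$ slightly beyond $r=1$, keeping $\Delta\Psi<0$ and $\partial_r\Psi>0$. Then compose it with a concave non-decreasing function which is the identity near $(-\infty,1]$ and becomes constant shortly afterwards. This extends $\Psi$ over $Q'$, with $\Delta\Psi\leq0$ everywhere, $\Psi>1$ for $r>1$, and $\Psi$ constant for $r\geq2$.

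Lemma \ref{thin}(2) now applies to three compact families: the segment from $\psi_0$ to $\Psi$, the functions $\Psi-t$ for $t\in I$, and the segment from $\Psi-1$ to $\tau(r)$ over $\{r\geq1\}$. The first and third give isotopies. The second gives a sweep (\ref{lev}), to which we apply Lemma \ref{sweep}. Up to collars, the trace of the $1$-surgery is the part of $Q\times D^2$ over the torpedo, and the region swept out is the rest. So the whole cobordism is $F\times D^j\times D^2$, as required.
\end{proof}

\section{Some invertible metrics}

In this section, $B$ and all $B$-structures are arbitrary.

\begin{Lemma}\label{relative}
Let $V$ be a cobordism from $N_0$ to $N_1$, relative to their possibly empty boundary, with $\dim V\geq3$. Let $E\to V$ be a psc-bundle with $\dim E=n+1$. Then $E$ links sufficiently collapsed metrics on $E|_{N_0}$ and $E|_{N_1}$ which agree on the boundary. If $E=P\times V$ for a psc-manifold $(P,g_P)$, then $E$ links any two psc-metrics $g_P+g_{N_0}$ and $g_P+g_{N_1}$ which agree on the boundary.
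\end{Lemma}

\begin{proof}
Cut $V$ into elementary cobordisms, and consider one of them. As $\dim V\geq3$, its handle has index or coindex at least two. So it exchanges $D^j\times S^{k-1}$ and $S^{j-1}\times D^k$, in one direction or the other, with $k\geq2$. Trivialise the bundle over the handle. Since the handle is contractible, we can deform the fibre metrics and the horizontal distribution to be constant over it. Choose the base metrics to be standard on the two pieces and to agree elsewhere. Lemma \ref{product} then links the collapsed metrics.

The choices made for successive handles are joined by paths which are constant near the boundary. There are finitely many paths, so a single scale for the fibres turns them all into isotopies. This proves the first statement. The second follows from (\ref{neck}), because shrinking $P$ increases the scalar curvature of a product.
\end{proof}

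\begin{Theorem}\label{bundle}
Let $E^n$ be the total space of a psc-bundle over a closed manifold $N$ of dimension at least two. Then its collapsed metrics are invertible. In particular, $[E]$ is neutral.
\end{Theorem}

\begin{proof}
Regard $E\times I\to N\times I$ as a $B$-cobordism from $E\sqcup-E$ to the empty manifold. Apply Lemma \ref{relative} and then Lemma \ref{inv}.
\end{proof}

By a {\em projective bundle} we mean a bundle with fibre $\HP^2$ and structure group $PSp(3)$, or a bundle with fibre $\CP^m$, $m\geq2$, and structure group $\Z/2$ acting by conjugation. These are psc-bundles.

\begin{Lemma}\label{proj}
The total space $E^n$ of a projective bundle over any closed manifold $N$ represents a neutral class.
\end{Lemma}

\begin{proof}
By Theorem \ref{bundle}, we may assume that $\dim N\leq1$. Write the fibre as $\K P^m$, and put $a=\dim_\R\K$. The bundle is trivial if $\K=\mathbb H$, since $PSp(3)$ is connected. If $\K=\mathbb C$, everything below is invariant under conjugation. In both cases, metrics on the fibre give locally product metrics on $E$.

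The complement of a ball in $\K P^m$ is the Hopf disk bundle $D$ over the psc-manifold $\K P^{m-1}$. Give $D$ the connection metric whose fibre is a fixed torpedo scaled by $\delta$. Its scalar curvature is at least $\scal(\K P^{m-1})-O(\delta^2)$, which is positive for small $\delta$. The boundary is a Berger sphere, and enlarging the Hopf fibres is an isotopy to the round sphere. Attach the corresponding slow cylinder and then a torpedo $D^{am}$. This defines a psc-metric on $\K P^m$, and hence a psc-metric $g$ on $E$.

Apply Lemma \ref{product} with $F=N$, $j=1$ and $k=am$. It links $g\sqcup g$ to the fibrewise connected sum. The cobordism embeds in $E\times I$, so it is a $B$-cobordism starting from $E\sqcup-E$.

In the connected sum, two slow cylinders lie back to back. Shortening the isotopy which they traverse deforms them to a product. Each fibre is then the double of $D$, which is an $S^a$-bundle over $\K P^{m-1}$ with double torpedo fibres. Deform these to round spheres through rotationally symmetric metrics of non-negative curvature. For small $\delta$, the estimate above shows that this is an isotopy. We arrive at a collapsed metric on an $S^a$-bundle whose base has dimension at least $a(m-1)\geq2$. By Theorem \ref{bundle} and Lemma \ref{inv}, the metric $g$ is invertible.
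\end{proof}

We turn to manifolds with singularities \cite{Baas}. Let $P_1,\dots,P_k$ be closed psc-manifolds. Let $V^{n+1}$ be a compact manifold with corners, with faces $\partial_0V,\dots,\partial_kV$, where $\partial_0V$ is closed and disjoint from the other faces. We say that $V$ has {\em singularities} $P_1,\dots,P_k$ if there are compatible decompositions
$$\bigcap_{i\in J}\partial_iV=V_J\times\prod_{i\in J}P_i,\qquad\emptyset\neq J\subset\{1,\dots,k\}.$$
Let $M(V)$ be the closed manifold $\partial_1V\cup\dots\cup\partial_kV$, with its corners rounded. That manifolds of this kind admit psc-metrics is the geometric part of the work of Jung and F\"uhring \cite{Fu}.

\begin{Lemma}\label{BS}
If $\dim P_i\leq n-2$ for all $i$, then $M(V)$ carries an invertible psc-metric.
\end{Lemma}

\begin{proof}
Choose compatible collars of the faces, with coordinates $r_i$. Call a metric on $V$ {\em adapted} if, on the intersection of the collars indexed by any $J$, it has the form $G_J+\sum_{i\in J}(g_i+dr_i^2)$. Here $G_J$ is a metric on $V_J$ and $g_i$ is a psc-metric on $P_i$. Adapted metrics exist, by downward induction on $J$.

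Take one, and replace each factor $g_i+dr_i^2$ by a slow cylinder which runs from $g_i$ at the inner end of the collar to $\epsilon^2g_i$ at the face. Along $\partial_iV$, the new scalar curvature is at least $\epsilon^{-2}\min\scal_{g_i}$ minus a constant independent of $\epsilon$. For small $\epsilon$, we thus obtain a metric which is adapted for shorter collars and has positive scalar curvature on them. Attaching cylinders extends these collars to any length $L$, with the same positive lower bound.

Fix a smooth convex function $\rho\geq0$ with $\rho(0)>1$ and $\rho=0$ on $[\frac12,\infty)$, and realise $M(V)$ as the hypersurface
$$\sum_{i=1}^k\rho(r_i/L)=1.$$
Locally, it is the Riemannian product of $V_J\times\prod_{i\in J}P_i$ with a hypersurface in $\R^J$ of curvature $O(L^{-2})$. So it has positive scalar curvature for large $L$.

We show by induction on $k$ that every psc-metric induced in this way from an adapted metric is invertible, for every $B$-structure on $M=M(V)$. If $k=0$, then $M$ is empty. Otherwise, cut $M$ along $r_k=3L/4$ to obtain
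$$M=C\cup(P_k\times N).$$
The second piece, on which $r_k\leq3L/4$, is a Riemannian product with $\dim N\geq2$. The metric is cylindrical near the cut.

View $N\times I$ as a relative cobordism from $N\sqcup N$ to $\partial N\times I$. By Lemma \ref{relative}, its product with $P_k$ links $M\sqcup-M$ to
$$C\cup\bigl(P_k\times\partial N\times[-3L/4,3L/4]\bigr)\cup C.$$
The cobordism embeds in $M\times I$, and so carries a $B$-structure. The last manifold is isometric to $M(V')$, where $V'$ is the double of $V$ along $\partial_kV$, with the doubled metric. As $V'$ has singularities $P_1,\dots,P_{k-1}$, the inductive hypothesis applies to it. By Lemma \ref{inv}, $M\sqcup-M$ is invertible, and therefore so is $M$.
\end{proof}

\section{The Main Theorem}\label{mainsec}

In case (a) of the Main Theorem, $X$ and $Y$ are full for $B=B\mathrm{Spin}\times B\pi$. In case (b), they are full for the homotopy pullback $B$ of $w_1:BO\to K(\Z/2,1)$ and $w:B\pi\to K(\Z/2,1)$. In that case $\Omega^B_n=MSO_n(T)$ and $H_n(B\pi;\Z^w)=H_n(T)$, where $T$ is the Thom spectrum of $\ell-1$ and $\ell$ is the line bundle on $B\pi$ defined by $w$. Taking fundamental classes gives homomorphisms
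$$U:\Omega_n^B\to ko_n(B\pi)\qquad\text{and}\qquad U:\Omega_n^B\to H_n(B\pi;\Z^w)$$
respectively. Parts (a) and (b) follow at once from the next statement.

\begin{Theorem}\label{main}
In both cases, every class in the kernel of $U$ is neutral.
\end{Theorem}

\begin{proof}
Let $x\in\ker U$. As the neutral classes form a subgroup, it suffices to show that $2^ax$ is neutral for some $a$, and that some odd multiple of $x$ is neutral. The descriptions of the kernel which we use are those of the existence theory \cite[Section 4]{RS}, \cite{Fu}.

\medskip
\noindent{\bf Away from 2.} We have
$$\Omega_*^{\mathrm{Spin}}[\tfrac12]=\Omega_*^{SO}[\tfrac12]=\Z[\tfrac12][P_1,P_2,\dots],\qquad\dim P_i=4i,$$
where $P_1=\CP^2$ and, for $i\geq2$, $P_i$ is a spin projective bundle with fibre $\HP^2$ \cite[Proposition 4.2]{KS}. After inverting $2$, the map $U$ identifies spin bordism with singularities $P_2,P_3,\dots$ with $ko$-homology. Likewise, it identifies oriented bordism with singularities $P_1,P_2,\dots$ with ordinary homology. (In each case $U$ is a map of commutative ring spectra, onto on coefficients, and the singularities form a regular sequence generating the kernel. So $U$ extends to the quotient, and is an equivalence there.)

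Hence $2^ax=[\partial_0V]$ for some $a$ and some $B$-manifold $V$ with finitely many of these singularities. Suppose that $\dim P_i\geq n-1$. Then $\dim V_{\{i\}}\leq1$, so $\partial_iV$ meets no other face. It is thus a closed projective bundle, and is neutral by Lemma \ref{proj}. The union of the remaining singular faces is neutral by Lemmas \ref{BS} and \ref{inv}. Since $[\partial V]=0$, the class $2^ax$ is neutral.

\medskip
\noindent{\bf At 2.} By Lemma \ref{proj}, it suffices to show that $\ker U\otimes\Z_{(2)}$ is generated by projective bundles. In the spin case, this is Stolz's theorem \cite{St}: for any space, the kernel of the map from spin bordism to $ko$-homology is $2$-locally generated by $\HP^2$-bundles with structure group $PSp(3)$.

In the other case we use the results of Wall \cite{Wall}. The spectrum $MSO_{(2)}$ is a wedge of Eilenberg--MacLane spectra, and all torsion in $\Omega^{SO}_*$ has order two. Modulo torsion, products of the $\CP^{2r}$ form a $2$-local basis. The torsion is spanned by the hypersurfaces dual to $w_1$ in products of the following manifolds: the spaces $\CP^{2r}$, the Dold manifolds $S^m\times_{\Z/2}\CP^{2r}$ with $m$ odd, and the mapping tori of the involutions of these Dold manifolds induced by a reflection of $S^m$. Here $r\geq1$ throughout.

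Each such product is a projective bundle, and its class $w_1$ is induced by a map from the base to $S^1$. Cut it along the preimage $P$ of a regular value. We obtain an oriented projective bundle $R$ with $\partial R=2P$, as bundles. Choose a basis of the torsion from among these manifolds $P$.

Let $A$ be a wedge of spheres, one for each free basis element of positive degree, and of mod $2$ Moore spectra, one for each torsion basis element. The basis elements and the null-bordisms $R$ define a map $A\to MSO$. Multiplying it by a section of $U:MSO_{(2)}\to H\Z_{(2)}$ gives a map
$$(S^0\vee A)\wedge H\Z_{(2)}\longrightarrow MSO_{(2)},$$
which is an isomorphism on homotopy groups. Now $U$ is multiplicative, and it vanishes on $A$ for degree reasons. So it vanishes on $A\wedge H\Z_{(2)}$.

It follows that $\ker U\otimes\Z_{(2)}$ lies in the image of $(A\wedge MSO_{(2)})_n(T)$. The spheres in $A$ contribute products of the free basis elements with closed $B$-manifolds. The Moore spectra contribute manifolds $(P\times N)\cup(R\times N')$, where $N$ is a $B$-manifold with $\partial N=2N'$. All of these are projective bundles, and the proof is complete.
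\end{proof}

\begin{proof}[Proof of part (c) of the Main Theorem]
Suppose that $X$ and $Y$ are full for $B$. Map $B\times Z$ to $BO$ by adding the stable normal bundle of $Z$. Then $X\times Z$ and $Y\times Z$ are full for $B\times Z$. Both are psc-bundles over $Z$, so their classes are neutral by Theorem \ref{bundle}. Hence their difference is neutral.
\end{proof}

We finish with some cases of the conjecture of Ebert and Wiemeler. Cases (4) and (5) below rely on the recent preprints \cite{OAI} and \cite{MWXYZ}, which are used nowhere else in this paper.

\begin{Corollary}\label{conj}
Let $X$ and $Y$ be closed connected manifolds of dimension $n\geq5$ which admit psc-metrics and have the same normal $2$-type, with fundamental group $\pi$. Then $\Rp(X)\simeq\Rp(Y)$ in each of the following cases.
\begin{enumerate}
\item $\pi$ is trivial. In particular, $\Rp(\CP^2\times\CP^2)\simeq\Rp(W^8)$, where $W^8$ is the non-trivial linear $S^6$-bundle over $S^2$.
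\item The universal covers are not spin, and $H_n(B\pi;\Z^w)=0$.
\item The manifolds are orientable, their universal covers are not spin, and $\pi$ is finite with periodic cohomology.
\item The manifolds are orientable, their universal covers are not spin, and $H_n(B\pi;\Z)$ is torsion-free.
\item The manifolds are spin, $\pi$ is torsion-free, and $ko_n(B\pi)\to KO_n(B\pi)$ is injective. The last two conditions hold whenever $\pi$ has cohomological dimension at most $n+4$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Case (2) is immediate from part (b) of the Main Theorem, and it contains the non-spin half of (1). The spin half, first proved in \cite{EW}, follows from (a) and the vanishing of the $\alpha$-invariant of a psc-manifold.

In case (3), the Sylow subgroups of $\pi$ are cyclic or generalised quaternion. So $H_n(B\pi;\Z)$ is generated by images of space forms $S(\K^m)/G$, where $\K=\mathbb C$ or $\mathbb H$ and $G$ is a finite group of unit scalars. Let $\gamma\subset\K P^1\times\K^2$ be the tautological line bundle. The natural map
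$$S(\gamma\oplus\K^{m-2})/G\longrightarrow S(\K^m)/G$$
has degree one. Its source is a psc-bundle over $S^2$ or $S^4$, whose fibre is a space form of dimension at least three. By Theorems \ref{bundle} and \ref{main}, every class in $\Omega_n^{SO}(B\pi)$ is neutral.

By \cite[Theorem 1.1]{OAI}, the fundamental class of a closed oriented psc-manifold vanishes in $H_n(B\pi;\mathbb Q)$. In case (4) it therefore vanishes integrally, and (b) applies.

By \cite[Theorem 1.3]{MWXYZ}, the Dirac class of a closed spin psc-manifold vanishes in $KO^\pi_n(\underline E\pi)$. For torsion-free $\pi$, this group is $KO_n(B\pi)$. So in case (5) both classes vanish in $ko_n(B\pi)$, and (a) applies. Finally, the cofibre of $ko\to KO$ has homotopy only in degrees at most $-4$. If $\pi$ has cohomological dimension at most $n+4$, the homology of $B\pi$ with coefficients in this cofibre vanishes in degree $n+1$. This gives the injectivity.
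\end{proof}

\begin{Remark}
Theorem \ref{bundle} with a point as base would imply the full conjecture. Our method stops at two-dimensional bases, because Lemma \ref{thin} has no analogue for $k=1$: the double of a domain in a psc-manifold need not admit a psc-metric. Also, for non-spin manifolds with spin universal cover we obtain part (c) and the results of Section 5, but no analogue of (a) or (b).
\end{Remark}

\end{document}
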